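\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\depth}{depth}

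\begin{document}

\title{Singular Loci and the Arithmetic Bertini Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Poonen's conjecture that a random hypersurface section of a smooth quasi-projective scheme over $\F_p$ rarely has non-isolated singularities, uniformly in $p$ and in the degree, and we find the exact rate of decay. It follows that his Bertini theorem for regular arithmetic schemes depends on the $abc$ conjecture alone, and that its analogue for normal schemes of dimension at least three holds unconditionally.
\end{abstract}

\maketitle

\section{Introduction}

A Bertini theorem asserts that a property of a quasi-projective scheme passes to many of its hypersurface sections. Over an infinite field this is usually a matter of counting dimensions, but over a finite field or over $\Z$ it requires a sieve. Poonen showed that if $X\subset\P^n_{\F_q}$ is smooth of dimension $r$, then the proportion of forms of degree $d$ which cut out a smooth divisor on $X$ tends to $\zeta_X(r+1)^{-1}$ as $d\to\infty$ (see \cite[Theorem 1.1]{Poo04}).

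To pass from finite fields to $\Z$ one needs estimates which hold for all primes at once. We will study the following quantity from this point of view. Write $S_d$ for the module of forms of degree $d$ in $x_0,\ldots,x_n$, and $H_f$ for the subscheme of $\P^n$ defined by $f\in S_d$.

\begin{definition}
Let $X\subset \P^n_{\F_q}$ be a smooth subscheme of pure dimension $r$. For $f\in S_d$, let $\Sigma(f)$ be the closed set of points of $H_f\cap X$ at which $H_f\cap X$ is not smooth of dimension $r-1$. For $b\geq 1$ we set
\[P_b(X,d)=\frac{\#\{f\in S_d : \dim\Sigma(f)\geq b\}}{\# S_d}.\]
We say that $X$ has \emph{complexity at most $\Delta$} if it is an open subscheme of a closed subscheme of $\P^n$ defined by forms of degree at most $\Delta$.
\end{definition}

The estimate needed for the sieve over $\Z$ was isolated by Poonen and left as a conjecture.

\begin{conjecture}\label{conj}(see \cite[Conjecture 5.2]{Poo04})
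Let $X\subset\P^n_\Z$ be an integral quasi-projective subscheme which is smooth over $\Z$. Then there is a constant $c>0$ such that $P_1(X_{\F_p},d)<c/p^2$ whenever $d$ and $p$ are sufficiently large.
\end{conjecture}

We prove this conjecture, together with an asymptotic formula for $P_b(X,d)$. By a \emph{$b$-plane of $X$} we mean a linear subspace $L\subset\P^n$ of dimension $b$ such that $L\cap X$ is dense in $L$. The forms with $L\cap X\subset\Sigma(f)$ make up a subspace of $S_d$, whose codimension we denote by $h_L(d)$. For $1\leq b\leq r$, put
\[h(d)=\binom{d+b}{b}+(r-b)\binom{d+b-1}{b}.\]
This is the value of $h_L(d)$ when $X=\P^r$. For $b=1$ it equals $rd+1$.

\begin{theorem}\label{T}
Given $n$ and $\Delta$, there is a constant $C$ with the following property. Let $q$ be any prime power, and let $X\subset\P^n_{\F_q}$ be a smooth subscheme of pure dimension $r$ and complexity at most $\Delta$. Then for all $1\leq b\leq r$ and all $d\geq 1$:
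\begin{enumerate}
\item $P_b(X,d)\leq q^{C-h(d)}$. In particular, $P_1(X,d)\leq q^{C-rd}$.
\item Every $b$-plane $L$ of $X$ satisfies $h(d)\leq h_L(d)\leq h(d)+Cd^{b-1}$, and
\[\Bigl|P_b(X,d)-\sum_L q^{-h_L(d)}\Bigr|\leq q^{-2h(d)+Cd^{b-1}},\]
where $L$ runs over the $b$-planes of $X$ defined over $\F_q$.
\end{enumerate}
\end{theorem}

The fibres of a subscheme of $\P^n_\Z$ have bounded complexity, and Conjecture \ref{conj} is trivial in relative dimension zero. So \ref{T}(1) proves the conjecture, even with $p^{-2}$ replaced by any fixed power of $p^{-1}$. We will prove \ref{T}(2) first and deduce \ref{T}(1) from it.

Poonen proved Conjecture \ref{conj} when the closure of $X_\Q$ in $\P^n_\Q$ has at most isolated singularities \cite[\S5]{Poo04}. For general $X$, his method of decoupling the partial derivatives gives a suitable bound when $d$ is large compared to $p$, and point counting gives one when $p$ is large compared to $d$. The difficulty is the range in between. On the geometric side, Slavov \cite{Slavov} showed that for $X=\P^r$ and $d$ large, the forms which are singular along a $b$-plane give the unique largest component of the locus $\dim\Sigma(f)\geq b$ (see also Tseng \cite{Tseng}). Theorem \ref{T} yields a statement of this kind for every $X$ (see Corollary \ref{geometric}). Linear subspaces also govern the estimates of Bruce and Erman \cite{BE} for random systems of parameters.

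The interest of Conjecture \ref{conj} comes from the following theorem. Here $\zeta_X(s)=\prod_x(1-\#\kappa(x)^{-s})^{-1}$, the product being over the closed points of $X$. The notion of density is recalled in Section \ref{sec:arith}.

\begin{theorem}\label{Poonen}\cite[Theorem 5.1]{Poo04}
Assume the $abc$ conjecture and Conjecture \ref{conj}. Let $X\subset\P^n_\Z$ be a regular quasi-projective subscheme of pure dimension $m$. Then the forms $f$ for which $H_f\cap X$ is regular of dimension $m-1$ have density $\zeta_X(m+1)^{-1}$.
\end{theorem}

Theorem \ref{T} removes the second hypothesis. It also gives Bertini theorems over $\Z$ which need neither.

\begin{theorem}\label{arith}
Let $X\subset\P^n_\Z$ be a quasi-projective subscheme of pure dimension $m$.
\begin{enumerate}
\item Suppose that $X$ is regular. The forms $f$ for which $H_f\cap X$ is regular of dimension $m-1$ outside finitely many closed points have density $1$. If the $abc$ conjecture holds, those for which it is regular of dimension $m-1$ everywhere have density $\zeta_X(m+1)^{-1}$.
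\item Suppose that $X$ is normal and $m\geq 3$. The forms $f$ for which $H_f\cap X$ is normal of dimension $m-1$ have density $\prod_x(1-\#\kappa(x)^{-1})$, where $x$ runs over the finitely many closed points with $\depth\sO_{X,x}=2$.
\end{enumerate}
\end{theorem}

Bertini theorems for normality over finite fields and discrete valuation rings were proved by Ghosh and Krishna \cite{GK}. In the setting of Arakelov geometry, Charles \cite{Charles} proved a Bertini theorem for irreducibility, and Wang \cite{Wang} one for regularity above the primes in a range which grows with $d$.

To prove Theorem \ref{T}, we slice $X$ by linear spaces defined over a large extension of $\F_q$. Suppose that $b=1$, and consider an affine hyperplane $x_1=\theta$, where the degree $e$ of $\theta$ over $\F_q$ is proportional to $d$. Although $f$ has coefficients in $\F_q$, its first order expansion along this hyperplane contains free parameters from $\F_{q^e}$. A dimension count over that field shows that $\Sigma(f)$ meets the hyperplane with probability at most $d^{O(1)}q^{-e}$. The factor $d^{O(1)}$, which ruins the same count over $\F_q$, is now harmless. On the other hand, a curve in $\Sigma(f)$ on which $x_1$ is not constant meets most of these hyperplanes. Averaging over $\theta$ already proves Conjecture \ref{conj}, and it makes no use of a compactification of $X$. As in \cite{Poo04}, the free parameters are exposed by adding a random perturbation to $f$.

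For the sharp estimate, we run this argument with several points in each slice, which disposes of singular loci of large degree (Section \ref{sec:large}). Those of bounded degree are few enough to be counted one at a time (Section \ref{sec:bounded}).

We write $\Fb$ for an algebraic closure of $\F_q$. Unless a field of definition is mentioned, algebraic sets, their points and their components are taken over $\Fb$. The \emph{degree} of a locally closed set is the sum of the degrees of the projective closures of all its irreducible components. Probabilities refer to the uniform distribution.

\section{Examples and Counterexamples}

The first three examples show that the exponents in Theorem \ref{T} cannot be improved. The last two explain the shape of the proof.

\begin{example}
Let $X=\P^r$ and $b=1$. Every line has $h_L(d)=rd+1$, so Theorem \ref{T}(2) reads
\[P_1(\P^r,d)=\frac{(q^{r+1}-1)(q^r-1)}{(q^2-1)(q-1)}\,q^{-rd-1}+O(q^{C-2rd}),\]
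uniformly in $q$ and $d$. Thus \ref{T}(1) is optimal up to the value of $C$.
\end{example}

\begin{example}
The number $h_L(d)$ may exceed $h(d)$. Let $L$ be a line on a smooth surface $X\subset\P^3$ of degree $a$. Its conormal bundle in $X$ is $\sO_L(a-2)$. Hence for large $d$ we have $h_L(d)=(d+1)+(d+a-1)=2d+a$, whereas $h(d)=2d+1$.
\end{example}

\begin{example}
Let $X\subset\P^2$ be a smooth conic, so that $r=b=1$ and $h(d)=d+1$. There are no lines, and $\dim\Sigma(f)=1$ exactly when $f$ vanishes on $X$. Therefore $P_1(X,d)=q^{-2d-1}=q^{1-2h(d)}$, and the error term in \ref{T}(2) is also optimal up to the value of $C$.
\end{example}

\begin{example}
No single slice detects all singular curves. Let $X=\A^2$, let $\theta\in\Fb$, and let $P$ be its minimal polynomial over $\F_q$. For $f=(P(x)y-1)^2$ the set $\Sigma(f)$ is a curve which dominates the $x$-axis but misses the line $x=\theta$. This is why we average over $\theta$.
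\end{example}

\begin{example}\label{inseparable}
In characteristic $p$, the plane curve $y=x^{p^j}$ has degree $p^j$, but it meets each horizontal line and each vertical line in a single point. So the coordinate projections cannot tell that its degree is large. The fibres of $x+y$, on the other hand, have $p^j$ points.
\end{example}

\section{Singular Loci of Large Degree}\label{sec:large}

In this section and the next, $X\subset\P^n_{\F_q}$ is as in Theorem \ref{T} and $1\leq b\leq r$. For $f\in S_d$ we define $\delta(f)$ to be $\infty$ if $\dim\Sigma(f)>b$, and otherwise to be the sum of the degrees of the $b$-dimensional components of $\Sigma(f)$. Thus $P_b(X,d)=\Prob(\delta(f)\geq1)$. Our aim here is the following estimate.

\begin{proposition}\label{large}
For every $K>0$ there are integers $\delta_0$ and $d_0$, depending only on $n$, $\Delta$ and $K$, such that
$\Prob(\delta(f)\geq\delta_0)\leq q^{-Kd^b}$ for all $d\geq d_0$.
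\end{proposition}

We will use B\'ezout's inequality in the following standard forms (see \cite[\S2]{Heintz}). A closed subset of $\A^N$ defined by any number of polynomials of degree at most $D$, where $D\geq1$, has degree at most $D^N$. The degree does not increase when we pass to an open subset, to the intersection with a hyperplane, or to the closure of the image under a linear map. The next two lemmas are well known consequences.

\begin{lemma}\label{grid}
Let $A_1,\ldots,A_N\subset\Fb$ be finite sets, each with at least $a\geq 1$ elements. If $Z\subset\A^N$ is closed of dimension at most $m$, then the proportion of the points of $A_1\times\cdots\times A_N$ which lie in $Z$ is at most $a^{m-N}\deg Z$.
\end{lemma}
\begin{proof}
We may assume that $Z$ is irreducible of dimension $m$. We use induction on $N$, the case $N=0$ being clear. Slice $Z$ by the hyperplanes $x_N=\alpha$ with $\alpha\in A_N$. If $x_N$ is constant on $Z$, at most one slice is nonempty, and the proportion is at most $a^{-1}\cdot a^{m-(N-1)}\deg Z$. Otherwise every slice has dimension at most $m-1$ and degree at most $\deg Z$, and the proportion is at most $a^{(m-1)-(N-1)}\deg Z$.
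\end{proof}

\begin{lemma}\label{image}
Let $W\subset\A^N$ be a closed set which dominates $\A^b$ under the projection to the first $b$ coordinates. Then the image of $W$ contains $\{R\neq0\}$ for some nonzero polynomial $R$ of degree at most $N\deg W$.
\end{lemma}
\begin{proof}
We may assume that $W$ is irreducible. If $\dim W>b$, then $(x_1,\ldots,x_b,x_j):W\to\A^{b+1}$ is dominant for some $j$. For general $\alpha\in\Fb$, some component of $W\cap\{x_j=\alpha\}$ then dominates $\A^b$, and we replace $W$ by it. So we may assume that $\dim W=b$.

For each $j>b$, the closure of the image of $W$ under $(x_1,\ldots,x_b,x_j)$ is a hypersurface of degree at most $\deg W$. Its equation involves $x_j$, because $W$ dominates $\A^b$. Let $R_j(x_1,\ldots,x_b)$ be its leading coefficient with respect to $x_j$, and let $R=\prod_j R_j$. Over $\{R\neq0\}$ the projection from $W$ is finite and dominant, hence surjective.
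\end{proof}

The next lemma avoids the behaviour seen in Example \ref{inseparable}. It is important that the projection is defined over $\F_q$, however small $q$ may be.

\begin{lemma}\label{projection}
Let $\Omega\supset\F_q$ be an algebraically closed field, and let $Z\subset\A^n_\Omega$ be a nonempty closed set of pure dimension $m\geq b$. There is a linear map $\pi:\A^n\to\A^b$ defined over $\F_q$ such that the geometric generic fibre of $\pi|_Z$, with its reduced structure, has pure dimension $m-b$ and degree at least $4^{-b}\deg Z$.
\end{lemma}
\begin{proof}
It is enough to treat $b=1$, since we can then repeat the argument on the geometric generic fibre. For a linear form $\ell$ over $\F_q$, let $\rho(\ell,Z)$ be the degree of the reduced geometric generic fibre of $\ell|_Z$, taken to be zero if this fibre is empty. We claim that the average of $\rho(\ell,Z)$ over all $\ell$ is at least $\frac14\deg Z$. Both sides are additive over the components of $Z$, so we may assume that $Z$ is irreducible.

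Let $\nu:Z'\to\P^n$ be the normalization of the projective closure of $Z$, and measure degrees of divisors on $Z'$ by $\nu^*\sO(1)$. Write $\sum_P m_PP$ for the pullback of the hyperplane at infinity, so that $\deg Z=\sum_P m_P\deg P$. Suppose that the differential of $\ell|_Z$ is not identically zero. Then $\Omega(Z)$ is separable over $\Omega(\ell)$, so the generic fibre of $\ell|_Z$ is geometrically reduced. Hence $\rho(\ell,Z)$ is the degree of the divisor of zeros of $\ell-t$ on $Z'$, with $t$ transcendental over $\Omega$. This equals the degree of the polar divisor of $\ell$. Moreover, $\ell$ has a pole of order exactly $m_P$ along $P$, unless the homogeneous form $\ell$ vanishes on $\nu(P)$.

Now fix $P$. The forms $\ell$ whose differential on $Z$ is zero lie in a proper subspace of $\F_q^n$, and so do the forms which vanish on $\nu(P)$. The proportion of forms lying in neither subspace is at least $(1-1/q)^2\geq\frac14$. So $P$ contributes at least $\frac14m_P\deg P$ to the average, and the claim follows.
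\end{proof}

We now describe $\Sigma(f)$ by equations. Fix one of the $n+1$ standard affine charts $\A^n\subset\P^n$, and identify $S_d$ with the space of polynomials of degree at most $d$. In this chart $X$ is open in a closed subscheme $V$ defined by polynomials $G_1,G_2,\ldots$ of degree at most $\Delta$. Let $J$ be their Jacobian matrix, and let $J_f$ be obtained from $J$ by appending the gradient of $f$ as a row. Put
\begin{align*}
V^\circ&=\{x\in V:\rank J(x)=n-r\},\\
\Sigma^+(f)&=\{x\in V: f(x)=0,\ \rank J_f(x)\leq n-r,\ \rank J(x)\geq n-r\}.
\end{align*}
The tangent space $T_xV$ has dimension $r$ for $x\in V^\circ$, so $\dim V^\circ\leq r$. The set $\Sigma^+(f)$ consists of the points $x\in V^\circ$ such that $f(x)=0$ and $df_x$ vanishes on $T_xV$. In particular, it contains $\Sigma(f)\cap\A^n$. It is open in a closed set defined by polynomials of degree at most $d+n\Delta$. All of this is unaffected by a linear change of coordinates over $\F_q$.

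The following lemma is the heart of the paper.

\begin{lemma}\label{slice}
Let $k\geq1$, and let $e_1,\ldots,e_b$ be pairwise coprime positive integers with $2(e_1+\cdots+e_b)+2k\leq d$. Put $e=e_1\cdots e_b$. Let $\theta_i\in\Fb$ have degree $e_i$ over $\F_q$, and let $\Lambda_\theta\subset\A^n$ be the linear space $x_1=\theta_1,\ldots,x_b=\theta_b$. Then
\[\Prob\bigl(\Sigma^+(f)\cap\Lambda_\theta\text{ has at least $k$ points}\bigr)\leq d^{C_1}q^{-ke},\]
where $C_1$ depends only on $n$, $\Delta$ and $k$.
\end{lemma}
\begin{proof}
Put $Q=q^e$ and $y=(x_{b+1},\ldots,x_n)$. Let $U$ be the space of polynomials
\[g=a_0(y)+\sum_{i=1}^b(x_i-\theta_i)\,a_i(y),\qquad \deg a_i\leq 2k-1\quad(0\leq i\leq b).\]
The coefficients of the $a_i$ identify $U$ with $\A^N$, where $N$ is bounded in terms of $n$ and $k$.

\noindent\underline{Step 1}: We realize the elements of $U(\F_Q)$ by polynomials over $\F_q$. Let $P_i$ be the minimal polynomial of $\theta_i$. Since $P_i$ is separable, the map
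\[\F_q[x_i]/(P_i^2)\longrightarrow\F_{q^{e_i}}[x_i]/\bigl((x_i-\theta_i)^2\bigr)\]
is injective, and so it is bijective by a count of dimensions. As the $e_i$ are pairwise coprime, the tensor product of the fields $\F_{q^{e_i}}$ over $\F_q$ is $\F_Q$. Hence
\[\F_q[x_1,\ldots,x_b]/\bigl(P_1(x_1)^2,\ldots,P_b(x_b)^2\bigr)\simeq\F_Q[x_1,\ldots,x_b]/\bigl((x_1-\theta_1)^2,\ldots,(x_b-\theta_b)^2\bigr).\]
Apply this to the coefficient of each monomial in $y$. For every $g\in U(\F_Q)$ we obtain a polynomial $\tilde g$ over $\F_q$, of degree at most $2\sum e_i+2k\leq d$, which is congruent to $g$ modulo the squares $(x_i-\theta_i)^2$. Thus $g$ and $\tilde g$ have the same value and the same differential at every point of $\Lambda_\theta$.

If $f_0\in S_d$ and $g\in U(\F_Q)$ are independent and uniformly distributed, then $f_0+\tilde g$ is uniformly distributed in $S_d$. It is therefore enough to fix $f_0$, and to bound the proportion of $g\in U(\F_Q)$ for which $\Sigma^+(f_0+g)\cap\Lambda_\theta$ has at least $k$ points.

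\noindent\underline{Step 2}: Consider the incidence set
\[I=\{(g,z_1,\ldots,z_k)\in U\times\Lambda_\theta^k:\text{the $z_j$ are distinct points of }\Sigma^+(f_0+g)\}.\]
We claim that $\dim I\leq N-k$. Let $z_1,\ldots,z_k$ be distinct points of $\Lambda_\theta$. Polynomials in $y$ of degree at most $2k-1$ can have arbitrary values and differentials at these points. To see this for $z_j$, multiply an arbitrary polynomial of degree at most one by the square of a product of $k-1$ linear polynomials which vanishes at the other points but not at $z_j$. Using $a_1,\ldots,a_b$ for the remaining partial derivatives, we see that an element of $U$ can have arbitrary values and differentials on $\A^n$ at $z_1,\ldots,z_k$.

It follows that the fibre of $I$ over a $k$-tuple of distinct points of $V^\circ\cap\Lambda_\theta$ is an affine subspace of $U$ of codimension $k(r+1)$. Such tuples form a set of dimension at most $kr$, and the claim follows.

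\noindent\underline{Step 3}: The set $I$ is open in a closed subset of $\A^{N+kn}$ defined by polynomials of degree at most $D=d+n\Delta+1$. So the closure of its image in $U$ has dimension at most $N-k$ and degree at most $D^{N+kn}$. By Lemma \ref{grid}, the proportion of $U(\F_Q)=\F_Q^N$ lying in this closure is at most $D^{N+kn}Q^{-k}$. Since $d\geq2$, we have $D^{N+kn}\leq d^{C_1}$ for a suitable $C_1$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{large}}]
Put $\gamma=(8b^2\,b!)^{-b}$, choose an integer $k$ with $k\gamma\geq K+1$, and set $\delta_0=(n+1)4^bk$. As $b\leq n$, it does no harm that these choices depend on $b$. Below, ``large'' means large in terms of $n$, $\Delta$ and $K$.

\noindent\underline{Step 1}: For a standard chart and a surjective linear map $\pi:\A^n\to\A^b$ over $\F_q$, let $E_\pi$ be the set of $f\in S_d$ such that the geometric generic fibre of $\pi$ on $\Sigma^+(f)$ has at least $k$ points. There are at most $(n+1)q^{nb}$ such sets. We claim that every $f$ with $\delta(f)\geq\delta_0$ lies in one of them.

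Suppose first that $\delta(f)$ is finite. In some chart, the closure $Z$ of the union of the $b$-dimensional components of $\Sigma(f)$ has degree at least $4^bk$. Lemma \ref{projection} gives a map $\pi$ whose geometric generic fibre on $Z$ has at least $k$ points, and in particular $\pi$ is surjective. These points lie in $\Sigma(f)$, because $Z\setminus\Sigma(f)$ has dimension less than $b$. If $\delta(f)=\infty$, we apply the same lemma to the closure, in a suitable chart, of a component of dimension greater than $b$. The generic fibre then contains infinitely many points of $\Sigma(f)$.

\noindent\underline{Step 2}: Fix the chart and $\pi$. After a linear change of coordinates over $\F_q$ we have $\pi=(x_1,\ldots,x_b)$. Let $f\in E_\pi$ and $d\geq 2$. We claim that there is a nonzero polynomial $R_f$ on $\A^b$, of degree at most $d^{C_2}$, such that $\Sigma^+(f)\cap\pi^{-1}(\theta)$ has at least $k$ points whenever $R_f(\theta)\neq0$. Here $C_2$ depends only on $n$, $\Delta$ and $k$.

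Choose $k$ distinct points in the geometric generic fibre. For each of them choose a minor of $J$ of size $n-r$ which does not vanish there (the empty minor being $1$), and for each pair choose a coordinate in which the two points differ. Let $\phi(z_1,\ldots,z_k)$ be the product of these minors and of these differences of coordinates. Let $W$ be the closed set of points $(\theta,z_1,\ldots,z_k,u)\in\A^{b+kn+1}$ satisfying $u\,\phi(z_1,\ldots,z_k)=1$ and
\[\pi(z_j)=\theta,\quad z_j\in V,\quad f(z_j)=0,\quad\rank J_f(z_j)\leq n-r\qquad(1\leq j\leq k).\]
It is defined by polynomials of degree at most $d+kn\Delta+k^2$, and it dominates $\A^b$ by construction. At any point of $W$, the $z_j$ are distinct points of $\Sigma^+(f)\cap\pi^{-1}(\theta)$. The claim now follows from B\'ezout's inequality and Lemma \ref{image}.

\noindent\underline{Step 3}: We average over $\theta$. Put $t=\lfloor d/(4b^2\,b!)\rfloor$ and $e_i=1+i\,b!\,t$ for $1\leq i\leq b$. A prime dividing $e_i$ does not divide $b!\,t$, and so it does not divide $e_j-e_i=(j-i)\,b!\,t$ for $j\neq i$. Thus the $e_i$ are pairwise coprime. We have $\sum e_i\leq b+d/4$, so for large $d$ the hypothesis of Lemma \ref{slice} holds. Also $e\geq t^b\geq\gamma d^b$ for large $d$.

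Let $A_i$ be the set of elements of degree $e_i$ over $\F_q$, and let $A=A_1\times\cdots\times A_b$. For large $d$ we have $\#A_i\geq q^{e_i}-2q^{e_i/2}\geq 2^t$. If $f\in E_\pi$, then by Lemma \ref{grid} the proportion of $\theta\in A$ with $R_f(\theta)=0$ is at most $d^{C_2}2^{-t}$, which is at most $\frac12$ for large $d$. Now count the pairs $(f,\theta)\in S_d\times A$ such that $\Sigma^+(f)\cap\Lambda_\theta$ has at least $k$ points. Step 2 bounds their proportion from below and Lemma \ref{slice} bounds it from above, giving
\[\tfrac12\Prob(E_\pi)\leq d^{C_1}q^{-ke}\leq d^{C_1}q^{-(K+1)d^b}.\]
By Step 1, we conclude that
\[\Prob(\delta(f)\geq\delta_0)\leq 2(n+1)\,d^{C_1}q^{nb-d^b}\cdot q^{-Kd^b}.\]
Since $q\geq 2$, the factor in front of $q^{-Kd^b}$ is at most $1$ for large $d$.
\end{proof}

\section{Singular Loci of Bounded Degree}\label{sec:bounded}

We now count the conditions imposed by a given singular locus, and then finish the proof of Theorem \ref{T}. Let $Z\subset\P^n$ be a closed set of pure dimension $b$ such that $Z\cap X$ is dense in $Z$. Let $h_Z(d)$ be the codimension of the space of $f\in S_d\otimes\Fb$ with $Z\cap X\subset\Sigma(f)$. If $Z$ is defined over $\F_q$, then so is this space, and
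\begin{equation}\label{linear}
\Prob(Z\cap X\subset\Sigma(f))=q^{-h_Z(d)}.
\end{equation}
In this section, implied constants depend only on $n$ and $\Delta$.

\begin{lemma}\label{conditions}
Let $Z$ be as above.
\begin{enumerate}
\item If $s=(r-b+1)\deg Z$ and $d\geq s$, then $h_Z(d)\geq s\binom{d-s+b}{b}$.
\item If $Z=L$ is a $b$-plane, then $h(d)\leq h_L(d)\leq h(d)+O(d^{b-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work over $\Fb$. Choose coordinates so that $Z$ misses the linear space $x_0=\cdots=x_b=0$. The projection $Z\to\P^b$ is then finite of degree $\deg Z$. Pass to the chart $x_0=1$, put $F=\Fb(x_1,\ldots,x_b)$, and consider the $F$-algebra
\[B=\prod_\eta\sO_{X,\eta}/\fm_\eta^2,\]
where $\eta$ runs over the generic points of $Z$. Since $\Fb$ is perfect, the map $\fm_\eta/\fm_\eta^2\to\Omega^1_X\otimes\kappa(\eta)$ is injective. Hence $Z\cap X\subset\Sigma(f)$ if and only if $f$ maps to zero in $B$. In other words, $h_Z(d)$ is the dimension over $\Fb$ of the image in $B$ of the polynomials of degree at most $d$.

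(1) Each $\sO_{X,\eta}$ is regular of dimension $r-b$, so $\dim_FB=(r-b+1)\sum_\eta[\kappa(\eta):F]=s$. The $\eta$ are distinct closed points of $\A^{n-b}_F$, so $B$ is generated over $F$ by $x_{b+1},\ldots,x_n$. It therefore has a basis $w_1,\ldots,w_s$ consisting of monomials of degree less than $s$. Thus the space of tuples $(a_1,\ldots,a_s)$ of polynomials in $x_1,\ldots,x_b$ of degree at most $d-s$ injects into $B$ by $(a_j)\mapsto\sum a_jw_j$. This gives the bound.

(2) We may take $L=\{x_{b+1}=\cdots=x_n=0\}$. The $F$-vector space $\fm_\eta/\fm_\eta^2$ has dimension $r-b$. It is generated by $x_{b+1},\ldots,x_n$, subject to the relations $\sum_{j>b}(\partial G_i/\partial x_j)|_L\,x_j=0$. After renumbering, we may assume that $1,x_{b+1},\ldots,x_r$ is a basis of $B$. Then the polynomials
\[a_0+\sum_{j=b+1}^r a_jx_j,\qquad a_0,a_j\in\Fb[x_1,\ldots,x_b],\]
with $\deg a_0\leq d$ and $\deg a_j\leq d-1$ inject into $B$. They form a space of dimension $h(d)$, which gives the lower bound.

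By Cramer's rule, there is a nonzero $\mu\in\Fb[x_1,\ldots,x_b]$ of degree at most $n\Delta$ such that, in this basis, the coordinates of each $\mu x_j$ with $j>r$ are polynomials of degree at most $n\Delta$. So for $f$ of degree at most $d$, the coordinates of $\mu f$ are polynomials of degree at most $d+n\Delta$. Multiplication by $\mu$ is injective on $B$, and hence
\[h_L(d)\leq(r-b+1)\binom{d+n\Delta+b}{b}=h(d)+O(d^{b-1}).\qedhere\]
\end{proof}

\begin{proposition}\label{two}
For all $d\geq1$ we have $\Prob(\delta(f)\geq2)\leq q^{-2h(d)+O(d^{b-1})}$.
\end{proposition}
\begin{proof}
By enlarging the implied constant, we may assume that $d$ is large in terms of $n$ and $\Delta$. Take $K=(n+1)2^{n+1}$, so that $2h(d)\leq Kd^b$, and let $\delta_0$ be given by Proposition \ref{large}. Then $\Prob(\delta(f)\geq\delta_0)\leq q^{-2h(d)}$.

Suppose that $2\leq\delta(f)<\delta_0$, and let $Z\subset\P^n$ be the closure of the union of the $b$-dimensional components of $\Sigma(f)$. It is defined over $\F_q$ and has degree $\delta(f)$. A closed set of pure dimension and degree at most $\delta_0$ is the common zero set of the forms of degree $\delta_0$ vanishing on it, as one sees by taking cones over it. Thus $Z$ is determined by a subspace of the $\F_q$-vector space $S_{\delta_0}$, and there are only $q^{O(1)}$ possibilities for $Z$. For each of them, the number $s$ of Lemma \ref{conditions}(1) is bounded and is at least $2(r-b+1)$. Hence
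\[h_Z(d)\geq 2(r-b+1)\binom{d-s+b}{b}\geq 2h(d)-O(d^{b-1}).\]
Summing \eqref{linear} over all these $Z$ finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T}}]
The bounds on $h_L(d)$ are Lemma \ref{conditions}(2). Let $\nu(f)$ be the number of $b$-planes $L$ of $X$, defined over $\F_q$, with $L\cap X\subset\Sigma(f)$. By \eqref{linear}, the mean of $\nu$ is $\sum_Lq^{-h_L(d)}$.

If $\delta(f)=0$, then $\nu(f)=0$. If $\delta(f)=1$, then $\Sigma(f)$ has a unique $b$-dimensional component, whose closure is a $b$-plane defined over $\F_q$, and so $\nu(f)=1$. In all cases $\nu(f)\leq q^{(n+1)^2}$, since this bounds the number of linear subspaces of $\P^n$ over $\F_q$. Therefore
\[\Bigl|P_b(X,d)-\sum_Lq^{-h_L(d)}\Bigr|\leq q^{(n+1)^2}\Prob(\delta(f)\geq2),\]
and \ref{T}(2) follows from Proposition \ref{two}. In particular,
\[P_b(X,d)\leq q^{-h(d)}\bigl(q^{(n+1)^2}+q^{-h(d)+O(d^{b-1})}\bigr).\]
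As $h(d)\geq d^b/b!$, the expression in parentheses is at most $q^{O(1)}$. This proves \ref{T}(1).
\end{proof}

Since our estimates are uniform in $q$, they also have a consequence over arbitrary fields.

\begin{corollary}\label{geometric}
Let $X\subset\P^n$ be a smooth subscheme of pure dimension $r$ and complexity at most $\Delta$ over an algebraically closed field. Consider the forms $f$ of degree $d$ such that $\dim\Sigma(f)\geq b$, but $\Sigma(f)$ does not contain $L\cap X$ for any $b$-plane $L$ of $X$. They form a constructible set of codimension at least $2h(d)-O(d^{b-1})$.
\end{corollary}
\begin{proof}
Spread $X$ out to a smooth scheme over a finitely generated subring of the field. By Chevalley's theorem and the constructibility of fibre dimensions, the set in question is the geometric generic fibre of a constructible set, whose other fibres are defined by the same condition. So we may assume that $X$ is defined over a finite field. Every $f$ in our set has $\delta(f)\geq2$. By the Lang--Weil estimate \cite{LW}, a constructible set of dimension $m$ has at least $\frac12q^m$ points over suitable arbitrarily large fields $\F_q$. Now apply Proposition \ref{two} over these fields.
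\end{proof}

\section{Bertini Theorems for Arithmetic Schemes}\label{sec:arith}

We now work over $\Z$, and identify $S_d$ with $\Z^N$ by means of the monomials. The \emph{upper density} and \emph{lower density} of a subset of $S_d$ are the upper and lower limits of the proportion of integer points of the box $\prod_i[-B_i,B_i]$ which lie in it, as the $B_i$ tend to infinity. Following \cite[\S5]{Poo04}, we let them do so one after another, and take the extreme value over all orderings. A set of forms has \emph{density} $\mu$ if its upper and lower densities in $S_d$ both tend to $\mu$ as $d\to\infty$. The unconditional results below also hold, with the same proofs, if the $B_i$ tend to infinity in an arbitrary manner.

For a fixed degree, the very large primes are handled by Ekedahl's sieve, in the form for boxes given by Poonen.

\begin{proposition}\label{Ekedahl}\cite{Ekedahl}, \cite[Lemma 5.1]{Poo03}
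Let $g_1,g_2\in\Z[t_1,\ldots,t_N]$ be relatively prime over $\Q$. The upper density of the set of $a\in\Z^N$ such that $g_1(a)$ and $g_2(a)$ have a common prime factor $p\geq M$ tends to zero as $M\to\infty$.
\end{proposition}

\begin{proposition}\label{finite}
Let $X\subset\P^n_\Z$ be any quasi-projective subscheme. For $f\in S_d$, let $D(f)$ be the set of closed points $x\in X$ at which a local equation of $H_f$ lies in $\fm_x^2\subset\sO_{X,x}$. Then the set of $f\in S_d$ for which $D(f)$ is infinite has upper density $O(2^{-d})$, where the implied constant depends on $X$.
\end{proposition}
\begin{proof}
By generic smoothness and Noetherian induction, $X$ is a finite union of integral locally closed subschemes, each smooth over $\Z$ or over some $\F_p$. The condition defining $D(f)$ persists on a subscheme through $x$. So we may assume that $X$ is one of these pieces. Let $r$ be its relative dimension.

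If $X$ is smooth over $\F_p$, then $D(f)$ is the set of closed points of $\Sigma(f\bmod p)$. There is nothing to prove if $r=0$, and otherwise the density in question is $P_1(X,d)\leq p^{C-d}$ by Theorem \ref{T}(1).

Suppose that $X$ is smooth over $\Z$. By the classical Bertini theorem, $H_f\cap X_\Q$ is smooth of dimension $r-1$ for all $f$ outside a proper closed subset of $\A^N_\Q$, hence outside a set of density zero. For such $f$, the locus in $H_f\cap X$ where it is not smooth of relative dimension $r-1$ lies over finitely many primes. So if $D(f)$ is infinite, then $\dim\Sigma(f\bmod p)\geq1$ for some $p$. In particular, we may assume that $r\geq1$.

Let $T\subset\A^N_\Z$ be the constructible set parametrizing the forms with $\dim\Sigma(f)\geq1$, and suppose that $d\geq C+2$. By Theorem \ref{T}(1), we have $\#T(\F_q)\leq q^{N-2}$ for every prime power $q$. By \cite{LW}, every fibre $T_{\F_p}$ has codimension at least two, and so the same holds for $T_\Q$. Hence there are $g_1,g_2\in\Z[t_1,\ldots,t_N]$, relatively prime over $\Q$, which vanish on $T_\Q$. They also vanish on $T_{\F_p}$ for all but finitely many $p$. Apply Proposition \ref{Ekedahl} to the primes $p\geq M$, and let $M\to\infty$. We find that the set of $f$ which reduce into $T$ modulo some prime has upper density at most
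\[\sum_pP_1(X_{\F_p},d)\leq\sum_pp^{C-d}=O(2^{-d}).\qedhere\]
\end{proof}

For the statement about normality we need a standard finiteness property of depth.

\begin{lemma}\label{depth}
Let $X\subset\P^n_\Z$ be a normal quasi-projective subscheme. Then the set $\Phi$ of points $x\in X$ with $\depth\sO_{X,x}=2<\dim\sO_{X,x}$ is finite. An effective Cartier divisor on $X$ satisfies Serre's condition $(S_2)$ if and only if it misses $\Phi$.
\end{lemma}
\begin{proof}
We may assume that $X$ is integral, and closed of codimension $c$ in an open subscheme $Y\subset\P^n_\Z$. Let $x\in\Phi$ and put $i=c+\dim\sO_{X,x}-2$, so that $i>c$. By the Auslander--Buchsbaum formula, $\sO_{X,x}$ has projective dimension $i$ over $\sO_{Y,x}$. Since $X$ satisfies $(S_2)$, the projective dimension at a proper generization $x'$ of $x$ in $X$ is at most $\max(c,\,c+\dim\sO_{X,x'}-2)<i$. So $x$ is a generic point of the support of $\mathcal{E}xt^i(\sO_X,\sO_Y)$. Only finitely many of these sheaves are nonzero, so $\Phi$ is finite.

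Passing to an effective Cartier divisor through $x$ lowers both the depth and the dimension by one. So the divisor satisfies $(S_2)$ exactly when $\depth\sO_{X,x}\geq\min(3,\dim\sO_{X,x})$ at each of its points. As $X$ satisfies $(S_2)$, this inequality fails precisely on $\Phi$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{arith}}]
(1) If $X$ is regular, then $H_f\cap X$ is regular of dimension $m-1$ at each of its closed points outside $D(f)$. So the first assertion follows from Proposition \ref{finite}. The second is Theorem \ref{Poonen}, since Conjecture \ref{conj} holds by Theorem \ref{T}(1).

(2) Let $\Gamma$ be a finite set of closed points of $X$, with its reduced structure. By Serre vanishing, $S_d\to H^0(\Gamma,\sO(d))$ is surjective for large $d$. So the forms which vanish at no point of $\Gamma$ have density $\prod_{x\in\Gamma}(1-\#\kappa(x)^{-1})$. The closure of a non-closed point of $X$ contains closed points with arbitrarily large residue fields. Hence the forms which vanish at a given non-closed point have density zero.

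We may therefore discard the forms which vanish at a generic point of $X$, at a non-closed point of $\Phi$, or at a non-regular point of codimension two. Indeed, the points of the last kind are generic points of the non-regular locus, so they are finite in number, and they are not closed since $m\geq3$. By Proposition \ref{finite}, we may also discard the forms for which $D(f)$ is infinite.

For the remaining forms, $H_f\cap X$ is an effective Cartier divisor whose points of codimension at most one lie in the regular locus $X_{\rm reg}$. The scheme $H_f\cap X_{\rm reg}$ is regular outside finitely many closed points, and these have codimension $m-1\geq2$ in it. Thus $H_f\cap X$ is regular in codimension one. By Serre's criterion and Lemma \ref{depth}, it is normal if and only if $f$ vanishes at no closed point of $\Phi$. Since $m\geq3$, these are exactly the closed points of depth two. Taking $\Gamma$ to be this set gives the stated density.
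\end{proof}

\begin{remark}
We do not remove the $abc$ conjecture from the second assertion of Theorem \ref{arith}(1). Our method needs $\Sigma(f)$ to meet almost every slice, so it says nothing about an isolated non-regular point above a large prime. Excluding such points is a problem about squarefree values of a discriminant. The same obstacle accounts for the hypothesis $m\geq3$ in \ref{arith}(2), since a one-dimensional normal scheme is regular.
\end{remark}

\begin{question}
How does the least constant $C$ in Theorem \ref{T} grow with $n$ and $\Delta$? For fixed $n$, can one take $C=O(1+\log\Delta)$ in \ref{T}(1)?
\end{question}

\end{document}
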